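\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\fsl{\mathfrak{sl}}
\def\fso{\mathfrak{so}}
\def\fsp{\mathfrak{sp}}
\def\eps{\epsilon}
\def\om{\omega}
\def\dd{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\LL{\mathcal{L}}
\def\VV{\mathcal{V}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theo}{Theorem}[section]
\newtheorem{theointr}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\title[Euler algebras and random strange attractors]{{\bf Euler algebras and random strange attractors for the Galerkin--Navier--Stokes equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent {\bf Abstract.} We determine the Lie algebra generated by the
linearizations of an irreducible quadratic vector field preserving energy and
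volume: it is special linear or symplectic. For the Galerkin truncations of the
Navier--Stokes equations, in every space dimension, it is special linear. This
settles the problem of projective hypoellipticity for these equations. We deduce
that, for random forcing and small viscosity, almost every realization of the
force drives ensembles of initial data exponentially fast to a fractal measure,
whose codimension is positive and tends to zero with the viscosity.

\section{Introduction}

Let $V$ be a Euclidean space of dimension $n$, endowed with a symmetric bilinear
product $B : V \times V \to V$. We write $b(x) = B(x,x)$ and $L_x = B(x,\cdot)$,
and call $V$ an \emph{Euler algebra} if
$$
\forall x \in V \quad \langle b(x), x \rangle = 0, \quad \tr L_x = 0 ,
$$
that is, if the flow of $b$ preserves energy and volume. An \emph{ideal} is a
subspace stable under all the $L_x$, and $V$ is \emph{simple} if $B \neq 0$ and
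the only ideals are $0$ and $V$. We let $\g \subset \fsl(V)$ denote the Lie
algebra generated by the $L_x$.

The main examples come from fluids. Let $f_1,\dots,f_d$ be an orthogonal basis of
$\R^d$, with arbitrary lengths, and $K = -K$ a finite set of nonzero vectors
$k = \sum k_i f_i$, $k_i \in \Z$. Let $V_K$ be the space of real divergence-free
trigonometric vector fields with frequencies in $K$, with the $L^2$ norm. It is
an Euler algebra, $B(u,u')$ being the orthogonal projection on $V_K$ of
$-\frac12 (u \cdot \nabla u' + u' \cdot \nabla u)$. The usual choices for $K$ are
the \emph{cube} $\max |k_i| \leq N$ and the \emph{ball} $\sum k_i^2 \leq N^2$.

Bedrossian, Blumenthal and Punshon-Smith showed in \cite{BBP1} that $\g$ governs
the hypoellipticity of the motion of tangent directions under a random force.
They applied this to the Lorenz 96 model. For $d=2$ and cubes with $N \geq 392$,
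the required condition on $\g$ was established by Bedrossian and Punshon-Smith
\cite{BP}, by a computer assisted proof. The remarks in \cite[\S 1.3]{BP} leave
open the smaller truncations, the three-dimensional equations, more general sets
of frequencies, and Zeitlin's model, to which their method does not apply. Our
first result determines $\g$ for all simple Euler algebras at once.

\begin{theointr} \label{th1}
Let $V$ be a simple Euler algebra. Then either $\g = \fsl(V)$, or
$\g = \fsp(V,\om)$ for some symplectic form $\om$. The constant vector fields and
$b$ generate the Lie algebra of all divergence-free polynomial vector fields in
the first case, and of all Hamiltonian ones in the second.
\end{theointr}

\begin{theointr} \label{th2}
Let $d \geq 2$, and let $K$ be a cube with $N \geq 2$ or a ball with $N \geq 3$.
Then $V_K$ is simple and $\g = \fsl(V_K)$.
\end{theointr}

We prove this for a larger class of sets $K$ (theorem \ref{thadm}), and also for
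Zeitlin's model.

\medskip

We then consider, for $0 < \eps \leq 1$, the stochastic equation
\begin{equation} \label{sde}
\dd x_t = (b(x_t) - \eps A x_t)\, \dd t + \sqrt{\eps} \sum_{j=1}^r X_j \, \dd W^j_t .
\end{equation}
Here $A$ is symmetric positive definite, $X_j \in V$, and the $W^j$ are
independent two-sided Brownian motions. For $V = V_K$ and $A = -\Delta$, this is
a rescaling of the Galerkin--Navier--Stokes equations with a fixed noise and
viscosity $\eps^{2/3}$. We say that the noise is \emph{saturating} if there are
subspaces $U_0 \subset \dots \subset U_l = V$, each spanned by zeros of $b$, with
$$
U_0 \subset \mathrm{span}(X_1,\dots,X_r), \qquad
U_{i+1} \subset U_i + \mathrm{span}\, B(U_i,U_i).
$$
In the situation of theorem \ref{th2} it is enough to force the frequencies
$\pm f_i$ and $\pm f_i \pm f_j$, $i \neq j$, whatever the value of $N$.

We denote by $\Phi_{s,t}$ the random flow of (\ref{sde}) from time $s$ to time
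$t$, and by $J_t$ the derivative of $\Phi_{0,t}$ at $x_0$. The flow acts on the
bundle $V \times S$ of unit tangent vectors, and on
$V^{(2)} = \{ (x,y) \in V^2 \ | \ x \neq y \}$. The resulting diffusions are the
\emph{projective process} and the \emph{two-point process}.

\begin{theointr} \label{th3}
Assume that $V$ is simple and that the noise is saturating.
\begin{enumerate}
\item The projective and two-point processes satisfy the parabolic H\"ormander
condition, uniformly in $\eps$, and are topologically irreducible.
\item There exists $\eta > 0$ with the following property. For $0 < p < n$,
$R > 0$ and $\eps$ small enough, there is a constant $C$ such that
$$
\forall t \geq 0 \ \ \forall (x_0,v) \in V \times S \qquad
\E\, |J_t v|^{-p} \leq C e^{\eta |x_0|^2} e^{- R \eps t}.
$$
\end{enumerate}
\end{theointr}

Either part implies that the top Lyapunov exponent satisfies
$\lambda_1/\eps \to \infty$, the first one through \cite[Theorem C]{BBP1} and the
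second one through Jensen's inequality. Positivity of $\lambda_1$ only controls
the moments with $p$ close to $0$, and we need the full range in (2) for our last
result.

Under these assumptions (\ref{sde}) has a unique stationary measure $\mu$, which
has a density. The law of the state at time $t$ \emph{given the force} is the
random probability measure
$$
\mu_t = \lim_{s \to -\infty} (\Phi_{s,t})_* \mu ,
$$
called the \emph{sample measure} (see \cite{LJ}). It is a point mass when
solutions subject to the same force synchronize. We prove that, for small $\eps$,
it is instead a fractal measure which is exponentially mixing.

\begin{theointr} \label{th4}
Assume that $V$ is simple and that the noise is saturating. There exists $c > 0$
such that the following holds for every $\delta > 0$ and all small enough $\eps$.
\begin{enumerate}
\item Almost surely, $\mu_0$ is carried by a set of Hausdorff dimension at most
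$n - c\eps$, and vanishes on all Borel sets of dimension less than $n - \delta$.
\item There exists $\gamma > 0$ such that, for every probability measure $\sigma$
on $V$ with bounded density and compact support, almost surely
$$
\| (\Phi_{0,t})_* \sigma - \mu_t \|_{H^{-n-1}(V)} = O(e^{-\gamma t})
\qquad (t \to + \infty).
$$
\end{enumerate}
\end{theointr}

As far as we know, theorems \ref{th3}(2) and \ref{th4} are new even for the
truncations treated in \cite{BP}. The constants depend on the truncation, and we
claim nothing about the untruncated equations. For these, in dimension 2, unique
ergodicity of the projective process was recently obtained in \cite{LLL,PR}.
Lyapunov exponents of truncations whose forcing is too degenerate for unique
ergodicity are studied in \cite{HS}.

\medskip

Our determination of $\g$ ends with a rank criterion from Marin's work on infinitesimal Hecke algebras
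\cite{MARIN}. There, the size of the group attached to a linear differential
system is read off from the Lie algebra generated by its coefficients. This Lie
algebra is then recognized from three facts: it acts irreducibly, its rank is at
least half the dimension, and one can decide on the generators whether it
preserves a bilinear form. The same three facts appear here for the system
$\dot{J}_t = (2 L_{x_t} - \eps A) J_t$. In \cite{MARIN} the rank is provided by
reflection subgroups. Here it is provided by the identity $L_x y = L_y x$, through
the prolongation argument of Cartan \cite{CARTAN}, Kobayashi--Nagano \cite{KN} and
Guillemin--Quillen--Sternberg \cite{GQS}. The two lemmas of \S 3 belong to that
classical theory, and their proofs are included for completeness.

Theorem \ref{th1} is proved in \S 2 and \S 3, and theorem \ref{th2} in \S 4. The
two parts of theorem \ref{th3} are proved in \S 5 and \S 6. For the second one we
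adapt the compactness and shearing argument of \cite{BBP1} to a principal
eigenfunction, in the spirit of \cite{BHN}. Theorem \ref{th4} is proved in \S 7.
The passage from negative moments to the two-point process, and then to almost
sure mixing, follows \cite{BS,DKK,BBP2}. On compact manifolds the dimension of
sample measures is given by a formula of Ledrappier and Young \cite{LY}, which we
do not use. Other models are considered in \S 8.

\section{Euler algebras}

We extend $B$ to $V_{\C} = V \otimes \C$ by bilinearity.

\begin{prop} \label{propirr}
If $V$ is a simple Euler algebra, then $\g_{\C}$ is semisimple and acts
irreducibly on $V_{\C}$.
\end{prop}
\begin{proof}
If $V_{\C}$ is reducible, the commutant of $\g$ in $\mathrm{End}(V)$ is a division
algebra other than $\R$, so it contains a complex structure. For this structure
$B$ is $\C$-linear in its second variable, hence $\C$-bilinear by symmetry. The
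flow $\varphi_t$ of $b$ then consists of entire maps with $|\varphi_t(x)| = |x|$.
These are linear by Liouville's theorem, whence $b = 0$, a contradiction. Finally,
an irreducible complex Lie algebra of traceless matrices is semisimple.
\end{proof}

In the examples $V_{\C}$ is \emph{graded}. By this we mean that
$V_{\C} = \bigoplus_{k \in \Gamma} V_k$ for a finitely generated abelian group
$\Gamma$, that $B(V_k,V_l) \subset V_{k+l}$, and that the support
$K = \{ k \ | \ V_k \neq 0 \}$ satisfies $K = -K$ and $K + k \neq K$ for all
$k \neq 0$. The last condition is automatic when $\Gamma$ is a lattice. The group
$\mathrm{Hom}(\Gamma,\C^{\times})$ acts by automorphisms of $V_{\C}$, and the
subspaces it stabilizes are the graded ones. We say that $V_{\C}$ is
\emph{graded simple} if $B \neq 0$ and its only graded ideals are $0$ and $V_{\C}$.

\begin{lemma} \label{lemgraded}
Assume that $V_{\C}$ is graded simple.
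\begin{enumerate}
\item $V$ is simple.
\item If $\g$ preserves a symplectic form $\om$, then $\om(B(x,y),z)$ is symmetric
in $x,y,z$, and $\om$ pairs $V_k$ perfectly with $V_{-k}$ for all $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum of the minimal ideals of $V_{\C}$ is stable under automorphisms, hence
equals $V_{\C}$. Thus $V_{\C}$ is a semisimple $\g$-module. Its commutant is
normalized by automorphisms, so it is spanned by homogeneous elements. Let
$T \neq 0$ be such an element, of degree $k$. Its kernel is a graded ideal, so $T$
is injective, $K + k = K$ and $k=0$. The eigenspaces of $T$ are then graded
ideals, and $T$ is a scalar. Therefore $V_{\C}$ is irreducible, which gives (1).

The invariance of $\om$ reads $\om(B(x,y),z) = \om(B(x,z),y)$, whence the
symmetry. By Schur's lemma $\om$ is unique up to a scalar, so it is homogeneous:
for some $m$ it pairs each $V_k$ perfectly with $V_{m-k}$. Then $m + K = m - K = K$
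and $m=0$.
\end{proof}

\section{Proof of the structure theorem}

In this section $V$ is a simple Euler algebra. Let $\p$ be the space of polynomial
vector fields $Y$ on $V_{\C}$ such that $DY(x) \in \g_{\C}$ for all $x$. It is a
Lie algebra for $[Y,Z] = DZ \cdot Y - DY \cdot Z$, because
$D[Y,Z] = \partial_Y DZ - \partial_Z DY + DZ\, DY - DY\, DZ$. It is graded by the
spaces $\p_j$ of homogeneous fields of degree $j+1$. We have $\p_{-1} = V_{\C}$
and $\p_0 = \g_{\C}$. Since $Db(x) = 2L_x$, we also have $b \in \p_1$.

\subsection{Elements of rank one}

\begin{lemma} \label{lemrankone}
The Lie algebra $\g_{\C}$ contains an endomorphism of rank one.
\end{lemma}
\begin{proof}
We first show that $\p$ has infinite dimension. Assume the contrary. If the
radical of $\p$ is nonzero, the last nonzero term $\mathfrak{a}$ of its derived
series is an abelian ideal. By differentiating a nonzero element of $\mathfrak{a}$
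we get $\mathfrak{a} \cap \p_{-1} \neq 0$, hence $\p_{-1} \subset \mathfrak{a}$ by
proposition \ref{propirr}. For $u,v \in \p_{-1}$ we then have
$2B(u,v) = [u,[v,b]] \in [\mathfrak{a},\mathfrak{a}] = 0$, which is excluded. So
$\p$ is semisimple, and the derivation acting by $j$ on $\p_j$ is inner. By
comparing degrees, it is the adjoint action of an element of $\p_0$. This element
is a nonzero scalar matrix, although it has trace $0$. This is a contradiction.

Now let $\mathcal{D}$ be the symmetric algebra of $V_{\C}$. We view it both as the
ring of differential operators with constant coefficients and as the ring of
polynomial functions on $V_{\C}^*$. The module $\mathcal{D} \otimes V_{\C}^*$ is
the graded dual of the space of polynomial vector fields, for the pairing
$(\partial \otimes \phi, Y) \mapsto \phi((\partial Y)(0))$. Let
$\g^{\perp} \subset V_{\C} \otimes V_{\C}^*$ be the annihilator of $\g_{\C}$. Then
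$\p$ is the annihilator of $\mathcal{D} \g^{\perp}$, so the finitely generated
$\mathcal{D}$-module $M = (\mathcal{D} \otimes V_{\C}^*)/\mathcal{D} \g^{\perp}$
has infinite dimension. Its support therefore contains a point $\xi \neq 0$ of
$V_{\C}^*$.

The fibre of $M$ at $\xi$ is the quotient of $V_{\C}^*$ by the elements
$\sum \xi(u_i) \phi_i$, for $\sum u_i \otimes \phi_i \in \g^{\perp}$. Since it is
nonzero, all these elements vanish on some vector $v \neq 0$. This means that
$x \mapsto \xi(x) v$ belongs to $\g_{\C}$.
\end{proof}

\subsection{The semisimple rank}

\begin{lemma} \label{lemrank}
The Lie algebra $\g_{\C}$ is simple, and $\rk \g_{\C} \geq n/2$.
\end{lemma}
\begin{proof}
The elements of rank one define a nonempty closed subvariety of
$\mathbb{P}(\g_{\C})$, stable under the adjoint group. It contains a point fixed
by a Borel subgroup. So the highest root vector $e_{\theta}$ of some simple ideal
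$\g_1$ has rank one. Write $\g_{\C} = \g_1 \times \g_2$ and, accordingly,
$V_{\C} = V' \otimes V''$. The rank of $e_{\theta}$ is a multiple of $\dim V''$,
hence $\dim V'' = 1$ and $\g_2 = 0$.

Under the $\fsl_2$ attached to $\theta$, the space $V_{\C}$ is the sum of $\C^2$
and of a trivial module. Thus the coroot of any long root has eigenvalues
$1,-1,0,\dots,0$. Choosing a basis of the Cartan subalgebra among these coroots,
we see that the nonzero weight spaces have total dimension at most
$2 \rk \g_{\C}$.

It remains to show that $0$ is not a weight. If it were, then by irreducibility
some root would be a weight, and so would be all the roots of the same length.
These cannot be long, as $\theta(\theta^{\vee}) = 2$. If they are short, one of
them, say $\beta$, satisfies $\beta(\theta^{\vee}) = 1$, because the short roots
span the dual of the Cartan subalgebra. Then $\theta - \beta = -s_{\theta}(\beta)$
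is another short root with this property, whereas the eigenvalue $1$ of
$\theta^{\vee}$ is simple.
\end{proof}

\subsection{Proof of theorem \ref{th1}}

We use the rank criterion of \cite[lemma 3.2]{MARIN}, only for simple Lie
algebras and in the following form: an irreducible simple subalgebra of
$\fsl_n(\C)$ of rank at least $n/2$ is conjugate to $\fsl_n$, $\fso_n$ or
$\fsp_n$. Indeed, by Weyl's dimension formula, the nontrivial irreducible modules
of dimension at most twice the rank are the natural modules in types $A$, $C$,
$D$, up to automorphisms and counting $A_3$ also as $D_3$.

Since $\fso_n$ has no element of rank one, $\g_{\C}$ is special linear or
symplectic. In the latter case the line of invariant bilinear forms is defined
over $\R$. The first assertion follows by comparing dimensions.

Thus $\p$ consists of the divergence-free, respectively Hamiltonian, polynomial
fields. Each $\p_j$ is an irreducible $\g_{\C}$-module, being the kernel of the
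contraction $S^{j+1} V_{\C}^* \otimes V_{\C} \to S^j V_{\C}^*$, respectively
$S^{j+2} V_{\C}^*$. The subalgebra generated by $\p_{-1}$ and $b$ contains the
$[v,b] = 2L_v$, hence $\p_0$, and then $\p_1$. Choose linear coordinates, with
$x_1,x_2$ a conjugate pair of Darboux coordinates in the symplectic case. For
$j \geq 1$, the bracket $[x_1^2 \partial_2, x_2^{j+1} \partial_1]$ is a nonzero
element of $[\p_1,\p_j]$. By induction this subalgebra is $\p$. \qed

\section{Galerkin truncations}

\subsection{Preliminaries}

The complexification of $V_K$ is graded by the lattice $\bigoplus \Z f_i$. For
$k \in K$, the component $V_k$ consists of the fields $a e_k$, where
$e_k(y) = \exp(\ii k \cdot y)$, $a \in \C^d$ and $a \cdot k = 0$.

Let $k,l \in K$ be linearly independent, with $m = k+l \in K$. Let $\Pi$ be the
plane that they span, $k \mapsto k^{\circ}$ a quarter turn of $\Pi$, and
$\Pi^{\perp} \subset \C^d$ its orthogonal. Write $u \in V_k$ and $u' \in V_l$ as
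$u = (c k^{\circ} + a) e_k$ and $u' = (c' l^{\circ} + a') e_l$, with
$a,a' \in \Pi^{\perp}$. Then $u \cdot \nabla u' + u' \cdot \nabla u$ equals
$\ii (k^{\circ} \cdot l)(cc'(l-k)^{\circ} + ca' - c'a) e_m$, so that
\begin{equation} \label{product}
B(u,u') = -\frac{\ii}{2}\, (k^{\circ} \cdot l)
\left( cc' \, \frac{|l|^2 - |k|^2}{|m|^2}\, m^{\circ} + c a' - c' a \right) e_m .
\end{equation}
Note that $c' \neq 0$ if and only if $u' \cdot k \neq 0$. We obtain three rules.
\begin{enumerate}
\item[(a)] If $u' \cdot k \neq 0$ and $|k| \neq |l|$, then $B(V_k,u') = V_m$.
\item[(b)] If $u' \cdot k \neq 0$, then $B(V_k,u') \supset \Pi^{\perp} e_m$.
\item[(c)] If $u' = a' e_l$ with $a' \in \Pi^{\perp}$, then $B(V_k,u') = \C a' e_m$.
\end{enumerate}
In particular $B(V_k,u') \neq 0$ for $u' \neq 0$, unless $d=2$ and $|k| = |l|$.

In the manner of \cite{EM,ROMITO}, we say that a symmetric set $Z$
\emph{generates} $K$ if one can pass from $Z$ to $K$ by successively adjoining
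pairs $\pm(k+l)$, where $k,l$ are already present, linearly independent, and of
different lengths. Let $Z_j = \{ k \ | \ 0 < \sum k_i^2 \leq j \}$. We call $K$
\emph{admissible} if it is generated by $Z_5$ when $d=2$, and by $Z_2$ when
$d \geq 3$.

\begin{lemma} \label{lemgen}
\begin{enumerate}
\item For $d=2$, the set $Z_2$ generates $Z_5$.
\item The cubes with $N \geq 2$ and the balls with $N \geq 3$ are admissible.
\item If $Z$ generates $K$ and the span of the $X_j$ contains $V_Z$, then the
noise is saturating in $V_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each of the following steps is performed for all choices of signs of the $f_i$,
with $j \neq i$. Starting from $Z_2$, we adjoin the $2f_i + f_j = f_i + (f_i+f_j)$,
and then the $2f_i = (2f_i+f_j) - f_j$. This proves (1).

For (2) we adjoin the remaining vectors $m$ by increasing value of
$\sum |m_i| \geq 3$, those on a coordinate axis coming last for each value. We can
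assume that all $m_i \geq 0$. If $m$ is not on an axis, choose $i$ with $m_i > 0$
and $|f_i|$ minimal. Then $m = f_i + (m - f_i)$, with $|m-f_i|^2 \geq 2|f_i|^2$.
If $m = m_i f_i$, we use $m = ((m_i-1) f_i + f_j) + (f_i - f_j)$. All these
vectors lie in the given cube or ball.

For (3) we take for $U_i$ the spaces attached to the intermediate sets. They are
spanned by the shear flows $a \cos (k \cdot y)$ and $a \sin (k \cdot y)$, which
are zeros of $b$, and (a) gives the required inclusions.
\end{proof}

Theorem \ref{th2} is thus a special case of the following one.

\begin{theo} \label{thadm}
If $K$ is admissible, then $V_K$ is simple and $\g = \fsl(V_K)$.
\end{theo}

By theorem \ref{th1} and lemma \ref{lemgraded}, we need to prove graded simplicity
and to exclude an invariant symplectic form.

\subsection{Graded simplicity} \label{secsimple}

We say that $K$ is \emph{good} if $V_K \otimes \C$ is graded simple.

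\begin{lemma} \label{lemadjoin}
A set generated by a good set is good.
\end{lemma}
\begin{proof}
We can assume $K = Z \cup \{ \pm m \}$, with $Z$ good and $m = k+l$ as in the
definition. Let $I$ be a graded ideal for $K$. Then $\bigoplus_{z \in Z} I_z$ is a
graded ideal for $Z$. If it is everything, then $I$ also contains $V_{\pm m}$, by
(a). If it is zero, then every $u' \in I_m$ satisfies
$B(V_{-k},u') = B(V_{-l},u') = 0$. As $|m|$ differs from $|k|$ or from $|l|$, this
forces $u' = 0$. Similarly $I_{-m} = 0$.
\end{proof}

\subsubsection{The case $d=2$}
Let $k,l,m$ be non-collinear vectors with sum $0$ and three different lengths. By
(a), a graded ideal containing the line $V_k$ contains $V_{-l}$ and $V_{-m}$, and
likewise after permuting or negating $k,l,m$. So $\{ \pm k, \pm l, \pm m \}$ is
good.

If $|f_1| \neq |f_2|$, we take $k = f_1$, $l = f_2$ and adjoin $f_1 - f_2$.
Otherwise we take $k = f_1$, $l = f_1+f_2$, and adjoin in turn
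$f_2 = (f_1+f_2) - f_1$, $2f_1 = (2f_1+f_2) - f_2$ and
$f_1 - f_2 = 2f_1 - (f_1+f_2)$. In both cases we reach a set between $Z_2$ and
$Z_5$. Thus $Z_5$ is good, and so is every admissible set.

\subsubsection{The case $d \geq 3$}
Let $I$ be a nonzero graded ideal for $Z_2$. If $I_{f_i+f_j} \neq 0$, then
$I_{f_i} \neq 0$, as we see by multiplying with $V_{-f_j}$. Up to changing the
order and the signs of the $f_i$, there is therefore $u' \in I_{f_1}$ with
$u' \cdot f_2 \neq 0$. We get $f_3 e_{f_1+f_2} \in I$ by (b), then
$f_3 e_{f_1} \in I$ by (c), and then $V_{f_3} \subset I$ by (a) with
$k = f_3 - f_1$. By (a) again, $V_{\pm f_i} \subset I$ implies
$V_{\pm f_j} \subset I$ for $j \neq i$ and arbitrary signs. So $I$ contains all the
$V_{\pm f_i}$.

Let $m = f_1+f_2$. By (b), $I$ contains $\Pi_1^{\perp} e_m$, where $\Pi_1$ is
spanned by $f_1,f_2$. For the same reason it contains $f_2 e_{f_1+f_3}$. Applying
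(b) to this element with $k = f_2 - f_3$, we get $\Pi_2^{\perp} e_m \subset I$,
where $\Pi_2$ is spanned by $f_1+f_3$ and $f_2-f_3$. As $\Pi_1 \cap \Pi_2 = \R m$,
we have $V_m \subset I$. The same holds for all the $\pm f_i \pm f_j$. Thus $Z_2$
is good, and so is every admissible set.

\subsection{Invariant forms} \label{secforms}

Assume that $\g$ preserves a symplectic form $\om$, and let $T$ be the symmetric
trilinear form $\om(B(x,y),z)$ of lemma \ref{lemgraded}.

For $d=2$, take $k = f_1+f_2$, $l = \pm (f_1 - f_2)$ and $m = -k-l$, so that
$|k| = |l|$. The two possible values of $|m|^2$ have sum $4|k|^2$, so we can choose
the sign in such a way that $|m| \neq |l|$. By (\ref{product}) we have
$B(V_k,V_l) = 0$ and $B(V_l,V_m) = V_{-k}$. The symmetry of $T$ gives
$\om(V_{-k},V_k) = 0$, which contradicts lemma \ref{lemgraded}.

For $d \geq 3$, take $k = f_1$, $l = f_2$, $m = -k-l$ and $a = f_3$. With
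$s = \frac{\ii}{2} k^{\circ} \cdot l \neq 0$, formula (\ref{product}) gives
$$
B(l^{\circ} e_l, a e_m) = - s\, a e_{-k}, \qquad
B(k^{\circ} e_k, a e_m) = s\, a e_{-l}, \qquad B(a' e_k, a e_m) = 0
$$
for all $a' \in \Pi^{\perp}$. Evaluating $T(l^{\circ} e_l, a e_m, a' e_k)$ in two
ways, we get $\om(a e_{-k}, a' e_k) = 0$. Let
$\om_k = \om(a e_{-k}, k^{\circ} e_k)$, and define $\om_l$, $\om_m$ similarly.
Evaluating $T(l^{\circ} e_l, a e_m, k^{\circ} e_k)$ in two ways, we get
$\om_k = -\om_l$. By cyclic permutation $\om_l = -\om_m$ and $\om_m = -\om_k$,
hence $\om_k = 0$. So $a e_{-k}$ is orthogonal to $V_k$, which is again a
contradiction. This proves theorem \ref{thadm}.

\section{Applications to hypoellipticity}

In \S 5, \S 6 and \S 7 we assume that $V$ is simple and that the noise is
saturating. We let $X_0(x) = b(x) - \eps A x$, and let $G$ be the connected linear
group with Lie algebra $\g$. By theorem \ref{th1}, $G$ is transitive on
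$V \setminus \{ 0 \}$. Hence $V \rtimes G$ is transitive on each of the manifolds
$$
\mathcal{M} = V, \quad V \times S, \quad V^{(2)}.
$$
A vector field $Y$ on $V$ induces a vector field $\tilde{Y}$ on $\mathcal{M}$, and
this operation preserves brackets. We omit the tilde for constant fields.

Equation (\ref{sde}) can be solved for each continuous path $W$. Indeed,
$y_t = x_t - \sqrt{\eps} \sum X_j W^j_t$ satisfies an ordinary differential
equation, with $|\langle y, \dot{y} \rangle| \leq C(1+|y|^2)$ on bounded intervals
of time. So the $\Phi_{s,t}$ are diffeomorphisms of $V$, which depend continuously
on the path. Their Jacobian is $e^{-\eps (t-s) \tr A}$.

The next two propositions prove theorem \ref{th3}(1).

\begin{prop} \label{prophorm}
Every affine vector field with linear part in $\g$ is a linear combination of
$X_1,\dots,X_r$ and of iterated brackets of length at least two of
$X_0,\dots,X_r$, with coefficients polynomial in $\eps$. In particular, finitely
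many of these fields span the tangent spaces of $\mathcal{M}$, uniformly on
compact sets and for $\eps \in [0,1]$.
\end{prop}
\begin{proof}
For constant fields $u,v$ we have $[u,[v,X_0]] = 2B(u,v)$. Since the noise is
saturating, this provides all the constant fields. We then get the linear fields
$2L_v = [v,X_0] + \eps A v$, and their brackets span $\g$. The last assertion
follows from transitivity.
\end{proof}

By H\"ormander's theorem (\cite{HORM}, and \cite{IK} for diffusions on a
manifold), the diffusion on $\mathcal{M}$ has transition densities for $t>0$, and
they are smooth in both variables. The next proof is a saturation argument, as in
\cite{AS}.

\begin{prop} \label{propcontrol}
For $z \in \mathcal{M}$, $t > 0$ and $O \subset \mathcal{M}$ open and nonempty, we
have $\Phi_{0,t}(z) \in O$ with positive probability.
\end{prop}
\begin{proof}
A \emph{controlled map} of duration $t$ is the map $\Phi_{0,t}$ attached to some
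continuous path. Let $\Sigma$ be the set of $C^1_{\mathrm{loc}}$ limits of
sequences of controlled maps whose durations tend to $0$. It is a closed
semigroup. It contains the translations $\tau_v$ for $v \in U_0$, as we see by
using steep linear paths.

Assume that $\tau_{sv} \in \Sigma$ for all real $s$, and let $\varphi_t$ be the
flow of $X_0$. Any limit of maps $\tau_{-sv} \circ \varphi_t \circ \tau_{sv}$ with
$t \to 0^+$ belongs to $\Sigma$. Such a map is the flow at time $1$ of
$$
t X_0(x+sv) = t X_0(x) + ts\, (2L_v x - \eps A v) + t s^2\, b(v).
$$
Let $c > 0$ and $|s| \to \infty$. Taking $t = c/s^2$, we get
$\tau_{c b(v)} \in \Sigma$. If $b(v) = 0$, taking $t = c/|s|$, we get in $\Sigma$
affine maps with linear parts $\exp(\pm 2c L_v)$.

For zeros $v,v'$ of $b$ we have $b(v \pm v') = \pm 2B(v,v')$. By induction on $i$,
$\Sigma$ contains the translations by $U_i$, hence all translations. Since $V$ is
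spanned by zeros of $b$, it then contains $V \rtimes G$.

Now choose $\Psi \in V \rtimes G$ with $\Psi(\varphi_t(z)) \in O$, and controlled
maps $\Psi_k \to \Psi$ of durations $t_k \to 0$. For large $k$, the controlled map
$\Psi_k \circ \varphi_{t-t_k}$ has duration $t$ and sends $z$ into $O$. The Wiener
measure has full support, and the conclusion follows.
\end{proof}

\section{Negative moments}

\subsection{Preliminaries}

Let $\alpha$ be the smallest eigenvalue of $A$, and
$$
\beta = \sum_{j=1}^r |X_j|^2, \qquad \eta = \frac{\alpha}{16 \beta}, \qquad
w(x) = e^{\eta |x|^2}, \qquad \theta(t) = e^{-\eps \alpha t}.
$$

\begin{lemma} \label{lemmom}
For $q \in \{ 1,2 \}$ and $c,T,\eps > 0$ there exists $C$ such that
$$
\forall x_0 \in V \ \ \forall t \in [0,T] \qquad
\E \left[ w(x_t)^q \exp \Big( c \int_0^t |x_s| \, \dd s \Big) \right]
\leq C\, w(x_0)^{q \theta(t)}.
$$
\end{lemma}
\begin{proof}
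For $s \leq t$, let $\eta_s = q \eta \theta(t-s)$ and
$Y_s = \exp(\eta_s |x_s|^2 + c \int_0^s |x_u| \dd u)$. By It\^o's formula and
$\langle b(x),x \rangle = 0$, the drift of $Y_s$ is at most $Y_s$ times
$$
- \eps \eta_s (\alpha - 2 \beta \eta_s) |x_s|^2 + c |x_s| + \eps \beta \eta_s .
$$
As $2 \beta \eta_s \leq \alpha/4$, this is bounded above by some constant $C'$. So
$e^{-C's} Y_s$ is a positive local supermartingale, and Fatou's lemma applies.
\end{proof}

In particular $\E\, w(x_1) \leq \frac12 w(x_0) + C$. It follows that there is a
stationary measure $\mu$, with $\mu(w) < \infty$. By \S 5 and Doob's theorem it is
unique, hence ergodic, and it has a density. It\^o's formula gives
$2 \alpha\, \mu(|x|^2) \leq \beta$.

The projective process $(x_t,v_t)$ has generator
$\LL = \tilde{X}_0 + \frac{\eps}{2} \sum_{j \geq 1} X_j^2$. Let
$h(x,v) = \langle v, (2L_x - \eps A) v \rangle$. We have
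$|J_t v| = \exp \int_0^t h(x_s,v_s) \dd s$. A matrix $M$ induces on $S$ a vector
field with divergence $\tr M - n \langle v, Mv \rangle$, so on $V \times S$
\begin{equation} \label{div}
\mathrm{div}\, \tilde{X}_0 = - 2 \eps \tr A - n h .
\end{equation}
For $0 \leq p \leq n$ we consider the positive semigroup
$$
Q^p_t \phi(x,v) = \E \left[ |J_t v|^{-p} \phi(x_t,v_t) \right]
$$
on the space of continuous functions with finite norm $\sup |\phi|/w$. It is well
defined by lemma \ref{lemmom}, where the case $q=2$ ensures continuity. We have
$\| Q^p_t \| = \sup Q^p_t w/w$, and we let
$$
\Lambda(p) = \lim_{t \to \infty} \frac{1}{t} \log \| Q^p_t \| .
$$
Since $\E |x_t|$ is bounded in $t$, Jensen's inequality gives
$\Lambda(p) > -\infty$. By H\"older's inequality $\Lambda$ is convex. Finally
$\Lambda(0) = 0$, because the operators $Q^0_t$ are uniformly bounded and fix the
constants.

\begin{lemma} \label{lemeigen}
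There is a nonzero smooth function $\psi$ on $V \times S$ such that
$0 \leq \psi \leq Cw$ and $(\LL - ph) \psi = \Lambda(p) \psi$.
\end{lemma}
\begin{proof}
By the Feynman--Kac formula, $u = Q^p_t \phi$ is a distributional solution of
$\partial_t u = (\LL - ph) u$ for $t>0$. To see this, multiply $\tilde{b}$ and $h$
by a cutoff in $|x|$, take $\phi$ smooth with compact support, and pass to the
limit; lemma \ref{lemmom} holds uniformly in the cutoff. This equation is
hypoelliptic, by proposition \ref{prophorm} and \cite{HORM}. By the closed graph
theorem, a locally bounded family of its solutions is thus locally equicontinuous.
As moreover $Q^p_1 w \leq C w^{\theta(1)}$ with $\theta(1) < 1$, the operator
$Q^p_1$ is compact.

By the Krein--Rutman theorem, its spectral radius $e^{\Lambda(p)} > 0$ has a
nonnegative eigenfunction $\phi$. The function $e^{-\Lambda(p) t} Q^p_t \phi$ has
period $1$ in $t$, and we take for $\psi$ its mean value.
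\end{proof}

\subsection{A rigidity lemma}

\begin{lemma} \label{lemrigid}
There is no probability measure $\pi$ on $V \times S$ which is invariant under the
flow of $\tilde{b}$ and satisfies, in total variation,
$\| (\tau_{sX_j})_* \pi - \pi \| \leq C|s|$ for all $s \in \R$ and
$1 \leq j \leq r$.
\end{lemma}
\begin{proof}
We first show that such a measure has a density. By proposition \ref{prophorm}
for $\eps = 0$, the complete analytic fields $\tilde{b}, X_1,\dots,X_r$ are bracket
generating on $V \times S$, which has dimension $D = 2n-1$. By Krener's theorem
\cite{KRENER}, for each point $z$ there are $Y_1,\dots,Y_D$ among them such that
$s \mapsto e^{s_D Y_D} \cdots e^{s_1 Y_1}(z)$ has rank $D$ somewhere. Let $\Psi_s$,
for $s \in \R^{D(r+1)}$, be the composition of the flows along the word
$(\tilde{b},X_1,\dots,X_r)$ repeated $D$ times. For every $z$, the analytic map
$s \mapsto \Psi_s(z)$ has rank $D$ somewhere, hence almost everywhere. So the mean
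of $(\Psi_s)_* \pi$ over a small cube centred at $0$ is absolutely continuous. On
the other hand $\| (\Psi_s)_* \pi - \pi \| \leq C \sum |s_i|$. Shrinking the cube,
we get that $\pi$ has a density $f$.

We now use the shearing argument of \cite{BBP1}. In the rest of this proof,
$z_t = (x_t,v_t)$ and $J_t$ refer to the deterministic flow $\varphi_t$ of $b$,
with $z_0$ distributed according to $\pi$. By (\ref{div}), invariance means that
$|J_t v_0|^n = f(z_t)/f(z_0)$ almost surely. The law of $z_t$ does not depend on
$t$, so the $|J_t v_0|$ are bounded in probability.

For given $x_0$ and $t$ there is a unit vector $e$ such that
$|J_t v| \geq \| J_t \| \, |\langle v,e \rangle|$ for all $v$. So the set where
$|x_0| \leq R$ and $|J_t v_0| < \delta \| J_t \|$ has volume $O_R(\delta)$,
uniformly in $t$. Since $\pi$ has a density, the $\| J_t \|$ are also bounded in
probability.

However, differentiating $\varphi_t(sx) = s \varphi_{st}(x)$ at $s=1$ gives
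$J_t x_0 = x_t + t\, b(x_t)$. The law of $b(x_t)$ does not depend on $t$, and it has
no atom at $0$ because $b$ is a nonzero polynomial map. Hence $|J_t x_0| \to \infty$
in probability, a contradiction.
\end{proof}

\subsection{Proof of theorem \ref{th3}(2)}

Since $\E |J_t v|^{-p} \leq \| Q^p_t \| \, w(x_0)$, it is enough to prove the
following.

\begin{prop} \label{propLambda}
For $0 < p < n$, we have $\Lambda(p)/\eps \to - \infty$ as $\eps \to 0$.
\end{prop}
\begin{proof}
Let $q \in \{ 1,2 \}$, and let $\psi$ be given by lemma \ref{lemeigen} for
$p = n/q$. Then
\begin{equation} \label{power}
(\LL - nh) \psi^q = q \Lambda(n/q) \psi^q + (q-1) \eps \sum_{j \geq 1} (X_j \psi)^2 .
\end{equation}
By (\ref{div}), the formal adjoint of $\LL - nh$ is
$$
\LL' = - \tilde{X}_0 + 2 \eps \tr A + \frac{\eps}{2} \sum_{j \geq 1} X_j^2 .
$$
The function $\rho = w^{-4}$ is a first integral of $b$, and
$$
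\LL' \rho \leq \eps \left( 2 \tr A - 8 \eta \alpha |x|^2 + 32 \eta^2 \beta |x|^2 \right) \rho
= \eps \left( 2 \tr A - 6 \eta \alpha |x|^2 \right) \rho .
$$
We normalize $\psi$ by $\int \psi^q \rho = 1$. We integrate (\ref{power}) against
$\rho$ times a cutoff, and remove the cutoff using $\psi^q \rho \leq C w^{-2}$ and
Fatou's lemma. This gives
\begin{equation} \label{energy}
\frac{q \Lambda(n/q)}{\eps} + (q-1) \sum_{j \geq 1} \int (X_j \psi)^2 \rho
+ 6 \eta \alpha \int |x|^2 \psi^q \rho \ \leq \ 2 \tr A .
\end{equation}
For $q=1$ we get $\Lambda(n) \leq 2 \eps \tr A$. As $\Lambda$ is convex and
$\Lambda(0) = 0$, it remains to prove the proposition for $p = n/2$.

Assume that $\Lambda(n/2)/\eps$ is bounded below along a sequence $\eps \to 0$. For
$q=2$, the three terms on the left of (\ref{energy}) are then bounded. So the
probability densities $\psi^2 \rho$ are tight, and along a subsequence they
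converge weakly to a probability measure $\pi$. By the Cauchy--Schwarz inequality,
the $X_j(\psi^2 \rho)$ are bounded in $L^1$ for $j \geq 1$. This gives
$\| (\tau_{sX_j})_* \pi - \pi \| \leq C|s|$.

Let $\chi$ be smooth with compact support. We have
$\LL'(\chi \rho) = - (\tilde{b} \chi) \rho + O(\eps) \rho$. Integrating
(\ref{power}) against $\chi \rho$, we get
$\int (\tilde{b} \chi) \psi^2 \rho = O(\eps)$, hence $\pi(\tilde{b} \chi) = 0$. Thus
$\pi$ is invariant under the flow of $\tilde{b}$, which contradicts lemma
\ref{lemrigid}.
\end{proof}

\section{Sample measures}

We fix $p \in (0,n)$ with $p \geq n - \delta$, and $\eps$ so small that
$\Lambda(p) < 0$. Unless otherwise stated, constants may depend on $p$ and $\eps$.

\subsection{The two-point process}

Let $P_t$ be the Markov semigroup on $V^{(2)}$, and
$$
\bar{w}(x,y) = \sqrt{w(x) w(y)}, \qquad F(x,y) = \bar{w}(x,y)\, |x-y|^{-p}, \qquad
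\VV = F + \bar{w}.
$$
The sublevel sets of $\VV$ are compact in $V^{(2)}$.

\begin{prop} \label{propharris}
There are a probability measure $\mu^{(2)}$ on $V^{(2)}$ with
$\mu^{(2)}(\VV) < \infty$, and constants $C, \gamma > 0$, such that
$$
| P_t \phi - \mu^{(2)}(\phi) | \leq C e^{-4 \gamma t}\, \VV
$$
for all $t \geq 0$ and all measurable $\phi$ with $|\phi| \leq \VV$.
\end{prop}
\begin{proof}
Choose $T > 1$ with $\| Q^p_T \| \leq 1/4$. The difference of two solutions has
derivative $(L_{x_t+y_t} - \eps A)(x_t - y_t)$. So the ratio
$\Delta_t = |x_t - y_t|/|x_0 - y_0|$ satisfies
$|\log \Delta_t| \leq C \int_0^t (1 + |x_s| + |y_s|) \dd s$. By the Cauchy--Schwarz
inequality and lemma \ref{lemmom}, we get for $t \leq T$
\begin{equation} \label{super}
P_t \bar{w} \leq C \bar{w}^{\theta(t)}, \qquad
P_t F \leq C \bar{w}^{\theta(t) - 1} F .
\end{equation}
In particular $P_T F \leq F/2$ outside some bounded subset of $V^2$.

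Now write $y_0 = x_0 + sv$, with $v \in S$ and $s > 0$. The random variable
$\bar{w}(x_T,y_T) \Delta_T^{-p}$ extends to a continuous function of $(x_0,v,s)$
for $s \geq 0$, with value $w(x_T) |J_T v|^{-p}$ at $s=0$. It is locally bounded in
$L^2$, by lemma \ref{lemmom} for $q=2$. So $P_T F/F$ extends continuously to $s=0$,
with value $Q^p_T w/w \leq 1/4$. It follows that $P_T F \leq F/2$ outside a compact
subset of $V^{(2)}$. Together with (\ref{super}), this gives
$$
P_T \VV \leq \tfrac12 \VV + C .
$$

The continuous density of $P_1$ is bounded below by a positive constant on some
product $O \times O'$ of nonempty open sets. The function $z \mapsto P_{T-1}(z,O)$
is lower semicontinuous, and positive by proposition \ref{propcontrol}. Hence, on
every sublevel set of $\VV$, the measures $P_T(z,\cdot)$ dominate a fixed nonzero
measure. These drift and minorization conditions are the hypotheses of Harris'
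theorem \cite{HM}. It gives a unique $P_T$-invariant probability measure
$\mu^{(2)}$, which integrates $\VV$, and the stated estimate when $t$ is a multiple
of $T$. By uniqueness $\mu^{(2)}$ is invariant under all the $P_t$. The estimate
then extends to all $t$, because $P_t \VV \leq C \VV$ for $t \leq T$ by
(\ref{super}).
\end{proof}

We recall why the sample measures exist. For bounded continuous $\phi$, the
integrals $\mu(\phi \circ \Phi_{-s,0})$ form a bounded martingale in $s$. So
$\mu_0$ exists almost surely as a weak limit, depends only on the past of the
noise, and has expectation $\mu$. Moreover $\mu_t = (\Phi_{0,t})_* \mu_0$. As
$\mu \otimes \mu$ is carried by $V^{(2)}$, proposition \ref{propharris} and
dominated convergence give
\begin{equation} \label{second}
\E [\mu_0 \otimes \mu_0] = \lim_{s \to \infty} (\mu \otimes \mu) P_s = \mu^{(2)} .
\end{equation}

\subsection{Proof of theorem \ref{th4}(1)}

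By (\ref{second}), the energy $\iint |x-y|^{-p} \dd \mu_0(x) \dd \mu_0(y)$ is almost
surely finite. By Frostman's criterion, every Borel set of positive $\mu_0$-measure
has dimension at least $p \geq n - \delta$.

For the upper bound, there is $C_0$ independent of $\eps$ such that two solutions
satisfy $| \frac{\dd}{\dd t} \log |x_t - y_t| \, | \leq C_0 (1+|x_t|)$ as long as
$|x_t - y_t| \leq 1$. Since $\mu(|x|^2) \leq \beta/2\alpha$, we can choose
$\kappa > C_0 (1 + \mu(|x|))$ independent of $\eps$. For an integer $k \geq 1$, let
$E_k$ be the set of points $x_0$ whose past trajectory satisfies
$$
|x_{-k}| \leq k, \qquad C_0 \int_{-k}^0 (1+|x_s|) \, \dd s \leq \kappa k .
$$
If we draw the noise and then $x_0$ according to $\mu_0$, the trajectory
$(x_t)_{t \in \R}$ is the stationary solution of (\ref{sde}), which is ergodic. By
Birkhoff's theorem, almost surely $\mu_0$-almost every point belongs to $E_k$ for
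all large $k$.

Let $x_0 \in E_k$ and $r_k = e^{-2 \kappa k}$. A solution starting at time $-k$ at
distance $e^{-\kappa k}$ from $x_{-k}$ stays within distance $1$ of $x_t$ until
time $0$, and ends at distance at least $r_k$ from $x_0$. So the open
$r_k$-neighbourhood of $E_k$ lies in the image under $\Phi_{-k,0}$ of the ball
$|x| \leq k+1$. This image has volume $O(k^n e^{-\eps k \tr A})$. Letting
$c = \tr A / 2 \kappa$, we get that $E_k$ is covered by $O(k^n r_k^{-n+c\eps})$
balls of radius $2r_k$. Therefore $\limsup E_k$ has dimension at most $n - c \eps$.
\qed

\subsection{Proof of theorem \ref{th4}(2)}

Let $\nu_t = (\Phi_{0,t})_* \sigma - \mu_t = (\Phi_{0,t})_* \nu_0$. By
(\ref{second}) we have
$$
\E \, (\sigma + \mu_0)^{\otimes 2}(\VV) = (\sigma \otimes \sigma)(\VV)
+ 2 (\sigma \otimes \mu)(\VV) + \mu^{(2)}(\VV).
$$
This is finite, because $p<n$, $\mu(w) < \infty$ and $\sigma$ has a bounded density
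with compact support. The signed measure $\nu_0$ has total mass $0$, and it is
independent of the future of the noise. So, for $|\phi| \leq \sqrt{w}$, proposition
\ref{propharris} gives
\begin{equation} \label{variance}
\E \, |\nu_t(\phi)|^2 = \E \ \nu_0^{\otimes 2} \left( P_t(\phi \otimes \bar{\phi})
- \mu^{(2)}(\phi \otimes \bar{\phi}) \right) \leq C e^{-4 \gamma t}.
\end{equation}
Let $\phi_{\xi}(x) = e^{\ii \langle \xi,x \rangle}$. After multiplication by the
phase $\phi_{\xi}(-\sqrt{\eps} \sum X_j W^j_t)$, the function
$t \mapsto \nu_t(\phi_{\xi})$ is absolutely continuous, and its derivative has
modulus $|\nu_t(\langle \xi, X_0 \rangle \phi_{\xi})|$. We apply (\ref{variance}) to
$\phi_{\xi}$, and to $\langle \xi,X_0 \rangle \phi_{\xi}$ which is bounded by
$C |\xi| \sqrt{w}$. This yields
$$
\E \sup_{k \leq t \leq k+1} |\nu_t(\phi_{\xi})|^2 \leq C (1+|\xi|^2) e^{-4 \gamma k}.
$$
Integrating against $(1+|\xi|^2)^{-n-1} \dd \xi$, we find that
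$$
\sum_{k \geq 0} e^{2 \gamma k} \sup_{k \leq t \leq k+1} \| \nu_t \|_{H^{-n-1}}^2
$$
has finite expectation. It is thus almost surely finite. \qed

\section{Special cases}

\subsection{Zeitlin's model}

Let $N \geq 2$, $M = 2N+1$ and $\Gamma = (\Z/M\Z)^2$. We represent the nonzero
elements of $\Gamma$ by the cube of size $N$ in $\Z^2$, which defines their
lengths. Zeitlin's model \cite{ZEITLIN} is the Euler algebra whose
complexification has the orthonormal basis $(e_k)_{k \neq 0}$, with
$\bar{e}_k = e_{-k}$ and
$$
B(e_k,e_l) = \frac12 \sin \left( \frac{2\pi \det(k,l)}{M} \right)
\left( \frac{1}{|l|^2} - \frac{1}{|k|^2} \right) e_{k+l}, \qquad e_0 = 0.
$$

\begin{prop}
This algebra is simple, and $\g = \fsl(V)$. A noise which forces all the modes in
$Z_2$ is saturating, so that theorems \ref{th3} and \ref{th4} apply.
\end{prop}
\begin{proof}
The support $\Gamma \setminus \{ 0 \}$ is stable under no nonzero translation, so
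lemma \ref{lemgraded} is available. For $0 < |\det(k,l)| \leq N$, the product
$B(e_k,e_l)$ is nonzero exactly when $|k| \neq |l|$, as for (\ref{product}) with
$d=2$. On the square lattice, all the pairs used in the proof of lemma
\ref{lemgen}, in \S \ref{secsimple} and in \S \ref{secforms} satisfy
$0 < |\det(k,l)| \leq N$. Moreover the real combinations of $e_k$ and $e_{-k}$ are
zeros of $b$. These proofs thus apply without change.
\end{proof}

\subsection{The Sabra shell model}

Let $N \geq 3$, let $a_1,a_2,a_3$ be nonzero real numbers with sum $0$, and let
$\kappa_j > 0$. The Sabra model \cite{SABRA} is the Euler algebra $V = \C^N$,
viewed as a real space, with
$$
b(u)_j = \ii \left( a_1 \kappa_{j+1} u_{j+2} \bar{u}_{j+1}
+ a_2 \kappa_j u_{j+1} \bar{u}_{j-1} - a_3 \kappa_{j-1} u_{j-1} u_{j-2} \right),
$$
where $u_j = 0$ for $j \notin [1,N]$.

\begin{prop}
This algebra is simple. A noise which spans the first two complex coordinates is
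saturating, so that theorems \ref{th1}, \ref{th3} and \ref{th4} apply.
\end{prop}
\begin{proof}
Let $m_1,m_2$ be a basis of $\Z^2$ and $m_{j+2} = m_{j+1} + m_j$. The $\pm m_j$ are
distinct. We grade $V_{\C}$ by giving the degrees $m_j$ and $-m_j$ to the lines
with coordinates $u_j$ and $\bar{u}_j$. For the triple $m_j, m_{j+1}, -m_{j+2}$ and
for its opposite, the three products are nonzero. As in \S \ref{secsimple}, a
graded ideal containing one of these six lines contains them all. Consecutive
triples overlap, so $V_{\C}$ is graded simple and lemma \ref{lemgraded} applies.
Finally $b$ vanishes on each complex coordinate axis, and we can take for $U_i$ the
sum of the first $i+2$ of them.
\end{proof}

\subsection{The smallest cube}

The bound on $N$ for cubes in theorem \ref{th2} cannot be lowered. Indeed, for
$d=2$, $|f_1| = |f_2|$ and $N=1$, formula (\ref{product}) shows that the modes with
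frequencies $\pm f_1, \pm f_2$ span a proper ideal of $V_K$.

\tableofcontents

\end{document}
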